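# The Determinant Identities from Matrix Powering Alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tzameret and Cook proved the multiplicativity of the integer determinant and the Cayley–Hamilton theorem in the theory $\mathbf{VNC}^2$. We prove them, over any commutative ring, in Soltys and Cook's theory $\mathrm{LAP}$ of matrix powering with open induction. They are therefore provable over $\mathbb Z$ in $V\#L$ and over $GF(2)$ in $V{\oplus}L$. This answers questions of Soltys–Cook, Cook–Fontes and Tzameret–Cook. The result for $V\#L$ is optimal: over $\mathbf{VTC}^0$, with the determinant allowed in comprehension, the identities imply all of $V\#L$. We also show that $\mathrm{LAP}$ proves $AB=I\to BA=I$, and that it no longer does so when powering is removed.

## 1 Introduction

The integer determinant and integer matrix powering are reducible to each other by $\mathbf{AC}^0$-reductions. Their common $\mathbf{AC}^0$-closure is the class $\mathsf{DET}\subseteq\mathbf{NC}^2$. It is natural to ask whether the basic properties of the determinant can be *proved* using only concepts from this class.

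Soltys and Cook [SC04] made the question precise with two theories: $\mathrm{LA}$ for elementary matrix algebra, and its extension $\mathrm{LAP}$ by matrix powering. In $\mathrm{LAP}$ they defined the determinant by Berkowitz's algorithm [Ber84]. They showed that the Cayley–Hamilton theorem, the cofactor expansion and the axiomatic definition of the determinant are equivalent there, and that all three follow from multiplicativity. They left open whether $\mathrm{LAP}$ proves any of them. Cook and Fontes [CF12] introduced the bounded arithmetic theories $V\#L$ and $V{\oplus}L$ for $\mathsf{DET}$ and $\oplus L$. They interpreted $\mathrm{LAP}$ in both and asked the same question for these theories [CF12, Open Problem 5.1].

Building on the short propositional proofs of Hrubeš and Tzameret [HT15], Tzameret and Cook [TC21] proved the identities over $\mathbb Z$ in $\mathbf{VNC}^2$, which contains $V\#L$. Their proof evaluates algebraic circuits of depth $O(\log^2 n)$, an operation not known to be in $\mathsf{DET}$, and they posed provability in $V\#L$ as an open problem. To our knowledge, $\mathbf{VNC}^2$ has remained the best upper bound. It underlies the formalization of matrix rank by Ken and Kuroda [KK23] and the recent formalization of rank-based circuit lower bounds [GGLST26].

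This work answers all three questions affirmatively and shows that $V\#L$ is exactly the theory needed over the integers.

**Organization.** Section 2 states the results and outlines the argument, and Section 3 describes the theories. Sections 4 to 7 prove the main theorem, and Section 8 derives its corollaries. Sections 9 and 10 prove the two optimality results. Section 11 lists open problems.

## 2 Overview

The *determinant identities* are

$$\det(AB)=\det(A)\det(B)\qquad\text{for } n\times n \text{ matrices } A,B, \tag{1}$$

$$\det(C)=c_{11}\cdots c_{nn}\qquad\text{for triangular } n\times n \text{ matrices } C. \tag{2}$$

Following [KK23], we write $\mathrm{LAP}_-$ for $\mathrm{LAP}$ without field inverses. Its scalars form an arbitrary commutative ring. Our results are as follows.

* **Provability (Theorem 7.1).** $\mathrm{LAP}_-$ proves (1), (2) and the Cayley–Hamilton theorem. Hence so do $V\#L$ over $\mathbb Z$ and $V{\oplus}L$ over $GF(2)$.
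* **Reversal (Theorem 9.1).** Suppose an extension of $\mathbf{VTC}^0$ proves (1) and (2) for a polynomially bounded function that it admits in comprehension. Then it contains $V\#L$ and proves that this function is Berkowitz's determinant.
* **Independence (Theorem 10.1).** The principle $AB=I\to BA=I$, which is provable in $\mathrm{LAP}_-$, is not provable in $\mathrm{LA}$.

**Defining the determinant.** We work with truncated power series. If a matrix $X$ has constant term $I$, then its principal submatrices can be inverted by geometric series. So the pivots of Gaussian elimination on $X$ are given by terms, and so is their product $\Delta(X)$. The determinant of an arbitrary matrix $A$ will turn out to be the coefficient of $t^n$ in $\Delta(I+tA)$.

**Proving the identities.** There are three steps.

1. We compute how $\Delta$ changes under a rank-one update. Changing one column at a time then gives $\Delta(XY)=\Delta(X)\Delta(Y)$.
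2. We show that the series $\Delta(I+tA)$ has degree at most $n$. The same argument gives the Cayley–Hamilton theorem.
3. We compare the coefficients of $t^{2n}$ in $\Delta\big((I+tA)(I+tB)\big)=\Delta(I+tA)\Delta(I+tB)$ to obtain (1).

### 2.1 Technical Challenges

Induction in $\mathrm{LAP}$ cannot use a hypothesis about all smaller matrices. It has to run along a sequence of matrices given in advance by a term. This mainly affects Step 2, since the usual proof of the degree bound expands recursively into minors.

The degree bound is easy for a companion matrix. To make $A$ similar to one, we would like to use the basis $e_1,Ae_1,\dots,A^{n-1}e_1$. These vectors may be dependent, and even when they are independent we cannot yet invert the matrix they form.

We therefore replace $A$ by $J-sA$, where $J$ is the shift matrix and $s$ is a second variable. The corresponding vectors now form a matrix with constant term $I$, which a geometric series inverts. We recover the statement about $A$ by keeping only the monomials in which $s$ and $t$ have the same exponent.

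Several ingredients come from earlier work. Products of Schur complements define the determinant in [HT15, TC21], and their power series form is behind the algorithms of Berkowitz and Chistov [Ber84, Chi85]. Replacing division by power series is due to Strassen [Str73], and Kaltofen [Kal92] combined it with Krylov sequences to compute determinants. Similarity to a sparse normal form is used in [HT15], with division, and in [Sol05], assuming a principle of linear independence. Our deformation makes such an argument possible with neither division nor extra assumptions.

### 2.2 Note on the Choice of Theory

Even for the result over $\mathbb Z$ it is useful to work in $\mathrm{LAP}_-$. Rings of truncated series have zero divisors, and Step 3 applies Step 2 over such a ring. This setting also removes the need to encode circuits or proofs, and no reflection principle is used.

## 3 Preliminaries

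### 3.1 The Theories LA and LAP

The theory $\mathrm{LA}$ [SC04] has three sorts.

* *Indices* have $0,1,+,\cdot,\le$, cut-off subtraction, quotient and remainder, with their basic axioms.
* *Scalars* form a field.
* *Matrices* have functions for their dimensions, their entries (zero out of range) and the sum $\Sigma$ of all entries. The axioms for $\Sigma$ are additive recursions on the dimensions. Matrices with the same dimensions and entries are equal.

For each scalar term $\tau(i,j)$ there is a term $\lambda ij\langle m,n,\tau\rangle$ for the $m\times n$ matrix with entries $\tau(i,j)$. Terms may be defined by cases, using Boolean combinations of comparisons between indices. Induction is allowed for open, that is quantifier-free, formulas.

$\mathrm{LAP}$ adds a function $(k,A)\mapsto A^k$, with axioms $A^0=I$ and $A^{k+1}=A^kA$ for square $A$. The theory $\mathrm{LAP}_-$ omits the scalar inverse and its axiom.

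As in [TS05, KK23], we treat these as first-order theories. By free-cut elimination they have the same open theorems as the original sequent calculi. A statement marked "in $\mathrm{LAP}_-$" is proved in an arbitrary model, where the indices may be nonstandard.

We use the following routine facts.

**Sums.** A family of scalars or matrices given by a term has a sum given by a term. Open induction proves linearity, splitting into blocks, shifting and reversing the range, telescoping, and interchange of two sums. These give the ring laws for matrices and block multiplication (cf. [SC04]). A further induction gives $A^iA^j=A^{i+j}$. None of this uses scalar inverses.

**Products.** The product $a_1\cdots a_k$ is the $(1,k+1)$ entry of the $k$th power of the matrix with superdiagonal $a_1,a_2,\dots$ and zeros elsewhere. It satisfies the usual recursion, so it can be split and reversed like a sum.

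**Families of equations.** A bounded family of scalar equations given by terms can be written as one matrix equation. It can therefore serve as an induction formula.

We write $e_i$ for the $i$th unit column, $X\langle k\rangle$ for the lower right $k\times k$ block of $X$, and $u\langle k\rangle$ for the last $k$ entries of a vector $u$. Products through an empty block are zero. Throughout, $n\ge1$.

### 3.2 Berkowitz's Algorithm

For an $n\times n$ matrix $A$ and $1\le k\le n$, write

$$A\langle k\rangle=\begin{pmatrix}a&r\\ c&A\langle k-1\rangle\end{pmatrix},$$

and put $\theta_{k,0}=1$, $\theta_{k,1}=-a$ and $\theta_{k,j+2}=-r\,A\langle k-1\rangle^{j}c$. Berkowitz's algorithm computes $b_{0,0}=1$ and

$$b_{k,j}=\sum_{i=0}^{\min(j,k-1)}\theta_{k,j-i}\,b_{k-1,i}\qquad(0\le j\le k). \tag{3}$$

This recursion is an iterated product of Toeplitz matrices, which [SC04] expresses by powering. As there, the characteristic polynomial, determinant and adjugate are

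$$p_A(z)=\sum_{j\le n}b_{n,j}z^{n-j},\qquad \det(A)=(-1)^nb_{n,n},\qquad \operatorname{adj}(A)=(-1)^{n-1}\sum_{j<n}b_{n,j}A^{n-1-j}.$$

### 3.3 The Theories V#L and V⊕L

We use the two-sorted framework of [CN10], with integers coded as binary strings. The theory $\mathbf{VTC}^0$ defines sums and products of integer matrices and proves their ring laws. Over $\mathbf{VTC}^0$, the theory $V\#L$ is axiomatized by the existence of the sequence $A^0,\dots,A^k$ for every square integer matrix $A$ and unary number $k$. The theory $V{\oplus}L$ is the analogue over $GF(2)$.

We identify each theory with its conservative extension by symbols for the functions of its class. These symbols may occur in $\Sigma^B_0$-comprehension and induction.

**Theorem 3.1 (Cook and Fontes [CF12]).** *Translate scalars as integers and the powering symbol as integer matrix powering. Then every open theorem of $\mathrm{LAP}$ for integral domains, and so every open theorem of $\mathrm{LAP}_-$, becomes a theorem of $V\#L$. The same holds for $GF(2)$ and $V{\oplus}L$.*

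## 4 Encoding Truncated Power Series in the Theory

Fix a model $\mathcal M$ of $\mathrm{LAP}_-$ with scalar ring $R$. The next lemma is a truncated version, for rings, of the interpretation of polynomials in [KK23].

**Lemma 4.1.** *For every index $N\ge1$ there is a model of $\mathrm{LAP}_-$ with the same indices as $\mathcal M$ and with scalar ring $R[t]/(t^N)$. Its terms and open formulas translate into terms and open formulas of $\mathcal M$, uniformly in $N$.*

*Proof.* Code a scalar $\sum_{a<N}f_at^a$ by its row of coefficients. Addition and truncated convolution are terms. The commutative ring axioms follow from the rules for sums.

Code an $m\times n$ matrix $X=\sum_{a<N}X_at^a$ by the $m\times nN$ matrix $\overline X=(X_0\mid\dots\mid X_{N-1})$. Positions in the code are addressed by quotient and remainder. Entries, $\Sigma$ and definitions by cases are computed coefficientwise, so their axioms are inherited from $\mathcal M$. Once a scalar term $\tau$ has been translated, translate $\lambda ij\langle m,n,\tau\rangle$ as the $\lambda$-term whose $(i,an+j)$ entry is the coefficient of $t^a$ in $\tau(i,j)$.

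It remains to define powering of a square matrix $X$. (Other matrices are first padded with zeros.) Let $T(X)$ be the matrix of $N\times N$ blocks whose $(a,b)$ block is $X_{b-a}$ for $a\le b$ and zero otherwise. Interchanging sums shows that the coefficient of $t^b$ in $YX$ is $\sum_{a\le b}Y_aX_{b-a}$. Thus $\overline{YX}=\overline Y\,T(X)$. The definition

$$\overline{X^k}:=\overline I\cdot T(X)^k$$

therefore satisfies both powering axioms.

Equality is equality of codes. So extensionality holds, open formulas translate into open formulas, and induction is inherited. ∎

Applying the lemma twice gives a model over $R[s,t]/(s^N,t^N)$. We will use its subring

$$S_{\le}=\Big\{\sum f_{ab}s^at^b\ :\ f_{ab}=0\text{ whenever }a>b\Big\}.$$

The statement that all entries of a matrix lie in $S_\le$ is an open formula of $\mathcal M$. By induction, $S_\le$ is closed under iterated sums and products, and matrices over $S_\le$ are closed under products and powers.

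A *definable homomorphism* is a ring homomorphism between two of the rings above that is given on codes by a term of $\mathcal M$, possibly with parameters. It acts entrywise on matrices. By open induction it commutes with iterated sums, hence with matrix products, and then with powers and iterated products.

The rules for sums show that inclusions, truncations and the substitution $s\mapsto t$ are definable homomorphisms. So is the substitution $t\mapsto tg$ in $R[t]/(t^N)$, for any series $g$. We need one further example.

**Lemma 4.2 (in $\mathrm{LAP}_-$).** *The map $\varphi:S_\le\to R[t]/(t^N)$ given by $\varphi\big(\sum f_{ab}s^at^b\big)=\sum_b f_{bb}t^b$ is a definable homomorphism.*

*Proof.* The map is additive and preserves $1$. If $a\le b$ and $a'\le b'$, then $a+a'=b+b'$ holds only when $a=b$ and $a'=b'$. Hence, for $f,g\in S_\le$ and $k<N$, the coefficient of $s^kt^k$ in $fg$ is $\sum_{b\le k}f_{bb}\,g_{k-b,k-b}$. ∎

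## 5 The Determinant Near the Identity

In this section the scalar ring is $R[t]/(t^N)$ or $R[s,t]/(s^N,t^N)$. Call a matrix *small* if its constant term is zero. Call a square matrix $X$ *near-identity* if $I-X$ is small.

If $E$ is small, induction on $j$ shows that $E^j$ has no monomial of total degree below $j$. Hence $E^{2N}=0$. By telescoping, a near-identity matrix $X$ has the two-sided inverse

$$X^{-1}:=\sum_{j<2N}(I-X)^j .$$

Any one-sided inverse of $X$ then equals $X^{-1}$. Near-identity matrices are closed under products, inverses and passing to $X\langle k\rangle$, and $(XY)^{-1}=Y^{-1}X^{-1}$. The $1\times1$ case shows that scalars with constant term $1$ are units.

**Definition 5.1.** Let $X$ be an $n\times n$ near-identity matrix, and write $X\langle k\rangle=\begin{pmatrix}a&r\\ c&X\langle k-1\rangle\end{pmatrix}$. Define

$$\pi_k(X):=a-r\,X\langle k-1\rangle^{-1}c,\qquad \Delta(X):=\prod_{k=1}^n\pi_k(X).$$

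These are terms, and their values have constant term $1$. Two properties follow from the definition.

* **(T)** If $X$ is triangular, then $\Delta(X)$ is the product of its diagonal entries. Indeed, $r=0$ or $c=0$ at each step.
* **(H)** Let $h$ be a definable homomorphism whose domain contains the entries of $X$, and suppose $h(X)$ is near-identity. Then $h(X^{-1})=h(X)^{-1}$ and $h(\Delta(X))=\Delta(h(X))$. Indeed, $h$ sends the inverse of each $X\langle k\rangle$ to an inverse of $h(X)\langle k\rangle$.

**Lemma 5.2 (Rank-one updates; in $\mathrm{LAP}_-$).** *If $X$ is near-identity, $u$ is a small column and $v$ is a row, then*

$$\Delta(X+uv)=\Delta(X)\,(1+vX^{-1}u).$$

*Proof.* Put $X'=X+uv$ and $\gamma_k=1+v\langle k\rangle X\langle k\rangle^{-1}u\langle k\rangle$, with $\gamma_0=1$. Each $\gamma_k$ is a unit. We show that

$$\pi_k(X')\,\gamma_{k-1}=\pi_k(X)\,\gamma_k\qquad(1\le k\le n). \tag{4}$$

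Open induction on $k$ then gives $\prod_{j\le k}\pi_j(X')=\gamma_k\prod_{j\le k}\pi_j(X)$, and the case $k=n$ is the lemma.

To prove (4), write

$$X\langle k\rangle=\begin{pmatrix}a&r\\ c&M\end{pmatrix},\qquad u\langle k\rangle=\begin{pmatrix}\alpha\\ x\end{pmatrix},\qquad v\langle k\rangle=(\beta\ \ y),\qquad W=M^{-1}.$$

Consider the scalars

$$\pi=\pi_k(X)=a-rWc,\qquad \gamma=\gamma_{k-1}=1+yWx,\qquad p=\alpha-rWx,\qquad q=\beta-yWc .$$

With $\xi=\pi^{-1}p$, block multiplication gives $X\langle k\rangle\begin{pmatrix}\xi\\ Wx-\xi Wc\end{pmatrix}=u\langle k\rangle$. Therefore

$$\gamma_k=1+\beta\xi+yWx-\xi\,yWc=\gamma+\pi^{-1}pq. \tag{5}$$

Multiplying out also verifies the Sherman–Morrison formula $(M+xy)^{-1}=W-\gamma^{-1}WxyW$. The off-diagonal blocks of $X'\langle k\rangle$ are $r'=r+\alpha y$ and $c'=c+\beta x$. They satisfy

$$r'Wx=\alpha\gamma-p,\qquad yWc'=\beta\gamma-q,\qquad r'Wc'=rWc+\alpha\beta+\alpha\beta\gamma-\alpha q-\beta p .$$

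Hence

$$\pi_k(X')=a+\alpha\beta-r'Wc'+\gamma^{-1}(\alpha\gamma-p)(\beta\gamma-q)=\pi+\gamma^{-1}pq. \tag{6}$$

By (5) and (6), both sides of (4) equal $\pi\gamma+pq$. ∎

**Lemma 5.3 (in $\mathrm{LAP}_-$).** *If $X$ and $Y$ are $n\times n$ near-identity matrices, then $\Delta(XY)=\Delta(X)\Delta(Y)$.*

*Proof.* Let $Y^{(j)}$ consist of the first $j$ columns of $Y$ followed by the last $n-j$ columns of $I$. It is near-identity and is given by a term in $j$. We prove the open formula

$$\Delta(XY^{(j)})=\Delta(X)\,\Delta(Y^{(j)})$$

by induction on $j\le n$. The case $j=0$ holds because $\Delta(I)=1$.

For the step, let $Z=Y^{(j-1)}$ and let $u$ be the small column $(Y-I)e_j$. Then $Y^{(j)}=Z+ue_j^T$ and $XY^{(j)}=XZ+(Xu)e_j^T$. By Lemma 5.2, passing from $j-1$ to $j$ multiplies the left side by $1+e_j^T(XZ)^{-1}Xu$ and the right side by $1+e_j^TZ^{-1}u$. These factors are equal because $(XZ)^{-1}X=Z^{-1}$. ∎

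## 6 From a Power Series to the Characteristic Polynomial

Let $A$ be any $n\times n$ matrix over $R$. Define scalars $d_j(A)$ and matrices $G_j(A)$ by the following equations over $R[t]/(t^N)$:

$$\Delta(I+tA)=\sum_{j<N} d_j(A)\,t^j,\qquad \Delta(I+tA)\,(I+tA)^{-1}=\sum_{j<N}G_j(A)\,t^j .$$

By (H), applied to truncation, their values do not depend on the choice of $N>j$. Expanding the inverse gives

$$G_j(A)=\sum_{i\le j}d_i(A)(-A)^{j-i},\qquad G_0(A)=I,\qquad G_{j+1}(A)+AG_j(A)=d_{j+1}(A)\,I. \tag{7}$$

The following proposition is the central step.

**Proposition 6.1 (in $\mathrm{LAP}_-$).** *We have $d_j(A)=0$ for all $j>n$, and $G_n(A)=0$.*

*Proof.* Take any $N>n$ and work over $R[s,t]/(s^N,t^N)$. Let $J$ be the shift matrix, so that $Je_i=e_{i+1}$ for $i<n$ and $Je_n=0$. Put

$$H=J-sA,\qquad X=I-tH,\qquad K=\big(e_1\mid He_1\mid\dots\mid H^{n-1}e_1\big).$$

The constant term of $H^{i-1}e_1$ is $J^{i-1}e_1=e_i$. Thus $K$ is near-identity, and we may put $w=K^{-1}H^ne_1$. None of $H$, $K$, $K^{-1}$ and $w$ involves $t$.

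*Computing $\Delta(X)$.* Comparing columns gives $HK=K(J+we_n^T)$, and so

$$XK=K\,(I-tJ-twe_n^T).$$

Apply Lemma 5.3 to both sides and cancel the unit $\Delta(K)$. This gives $\Delta(X)=\Delta(I-tJ-twe_n^T)$.

By (T), $\Delta(I-tJ)=1$. Also $e_n^TJ^j$ equals $e_{n-j}^T$ for $j<n$ and is zero for $j\ge n$. Lemma 5.2 now yields

$$\Delta(X)=1-t\,e_n^T(I-tJ)^{-1}w=1-\sum_{i=1}^nw_i\,t^{n+1-i}. \tag{8}$$

In particular, $\Delta(X)$ has degree at most $n$ in $t$.

*The coefficient of $t^n$ in $\Delta(X)X^{-1}$.* Since $X^{-1}=\sum_jt^jH^j$, equation (8) shows that this coefficient is

$$Q=H^n-\sum_{i=1}^nw_iH^{i-1}.$$

We have $Qe_1=H^ne_1-Kw=0$. The matrix $Q$ commutes with every power of $H$, so $QH^je_1=0$ for all $j$. Thus $QK=0$, and multiplying by $K^{-1}$ gives $Q=0$.

*Returning to $A$.* The entries of $X=I-tJ+stA$ lie in $S_\le$, and $\varphi(X)=I+tA$. By Lemma 4.2 and (H), $d_j(A)$ is the coefficient of $s^jt^j$ in $\Delta(X)$. By (8) it vanishes for $n<j<N$. Likewise, $G_n(A)$ is the coefficient of $s^nt^n$ in $\Delta(X)X^{-1}$, which vanishes because $Q=0$. Since $N$ was arbitrary, the proposition follows. ∎

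We can now identify these coefficients with those of Berkowitz's algorithm.

**Lemma 6.2 (in $\mathrm{LAP}_-$).** *For $j\le n$ we have $b_{n,j}=(-1)^jd_j(A)$. Consequently,*

$$\det(A)=d_n(A),\qquad \operatorname{adj}(A)=G_{n-1}(A),\qquad p_A(A)=(-1)^nG_n(A).$$

*Proof.* Take $N>n$. In the notation of Section 3.2,

$$\pi_k(I+tA)=1+ta-t^2\,r\,(I+tA\langle k-1\rangle)^{-1}c=\sum_i\theta_{k,i}(-t)^i .$$

By definition, $\Delta(I+tA\langle k\rangle)=\pi_k(I+tA)\,\Delta(I+tA\langle k-1\rangle)$. The last factor has degree at most $k-1$. This is Proposition 6.1 when $k>1$, and the factor is $1$ when $k=1$.

Comparing coefficients shows that the scalars $(-1)^jd_j(A\langle k\rangle)$ satisfy recursion (3). They therefore equal $b_{k,j}$, by induction on $k$ applied to the equality of the two coefficient vectors. The three consequences follow from the definitions and (7). ∎

## 7 Wrapping Up

**Theorem 7.1 (Main theorem).** *$\mathrm{LAP}_-$ proves the determinant identities (1) and (2) and the Cayley–Hamilton theorem $p_A(A)=0$. These statements are also provable over $\mathbb Z$ in $V\#L$ and over $GF(2)$ in $V{\oplus}L$.*

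*Proof.* By Theorem 3.1 it suffices to argue in $\mathrm{LAP}_-$. The Cayley–Hamilton theorem follows from Proposition 6.1 and Lemma 6.2.

*Identity (2).* By (T), $\Delta(I+tC)=\prod_{i\le n}(1+tc_{ii})$. Induction on $k$ shows that the product of the first $k$ factors has degree at most $k$, and that its coefficient of $t^k$ is $c_{11}\cdots c_{kk}$. Take $k=n$ and apply Lemma 6.2.

*Identity (1).* Take $N=2n+1$. Over $R[s,t]/(s^N,t^N)$ put

$$X=I+t(A+B+sAB),\qquad \Delta(X)=\sum f_{ab}\,s^at^b .$$

The entries of $X$ lie in $S_\le$, so $f_{ab}=0$ for $a>b$. By Lemma 4.1, Proposition 6.1 holds over the ring $R[s]/(s^N)$. Applying it to the matrix $A+B+sAB$ gives $f_{ab}=0$ for $b>n$.

Since $\varphi(X)=I+tAB$, property (H) gives

$$f_{nn}=d_n(AB).$$

The substitution $s\mapsto t$ sends $X$ to $(I+tA)(I+tB)$. So (H) and Lemma 5.3 give

$$\sum f_{ab}\,t^{a+b}=\Delta(I+tA)\,\Delta(I+tB).$$

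On the left, only terms with $a\le b\le n$ occur, so the coefficient of $t^{2n}$ is $f_{nn}$. On the right, both factors have degree at most $n$, so this coefficient is $d_n(A)d_n(B)$. By Lemma 6.2, $\det(AB)=\det(A)\det(B)$. ∎

## 8 Corollaries

In [TC21] the characteristic polynomial is defined as $\det(zI-A)$. We first check that this provably agrees with $p_A$.

**Corollary 8.1 (in $\mathrm{LAP}_-$).** *For all scalars $y,z$,*

$$\det(zI+yA)=\sum_{j\le n}d_j(A)\,y^jz^{n-j}.$$

*In particular, $\det(zI-A)=p_A(z)$, both for scalars $z$ and as an identity of polynomials.*

*Proof.* Take $N>n$ and put $\tau=yt(1+zt)^{-1}$. Then $I+t(zI+yA)=\big((1+zt)I\big)(I+\tau A)$. By Lemma 5.3, (T), (H) for $t\mapsto\tau$, and Proposition 6.1,

$$\Delta\big(I+t(zI+yA)\big)=(1+zt)^n\sum_{j\le n}d_j(A)\tau^j=\sum_{j\le n}d_j(A)\,y^jt^j(1+zt)^{n-j}.$$

Now compare the coefficients of $t^n$. For the polynomial identity, apply the result over $R[z]/(z^{N})$. ∎

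Let $A[i|j]$ denote $A$ with row $i$ and column $j$ deleted.

**Corollary 8.2.** *$\mathrm{LAP}_-$, and hence $V\#L$ and $V{\oplus}L$, prove the following for $n\times n$ matrices.*

1. $A\operatorname{adj}(A)=\operatorname{adj}(A)A=\det(A)I$.
2. *The inversion principle $AB=I\to BA=I$.*
3. *The determinant is multilinear and alternating in the rows and in the columns, and $\det(I)=1$.*
4. *The cofactor expansion $\det(A)=\sum_j(-1)^{i+j}a_{ij}\det(A[i|j])$.*

*Proof.* Part 1 follows from (7) with $j=n-1$, since $G_n(A)=0$ and $G_{n-1}(A)$ commutes with $A$.

For part 2, suppose $AB=I$. Then $\det(A)\det(B)=1$, so $L=\det(B)\operatorname{adj}(A)$ satisfies $LA=I$. Hence $L=LAB=B$, and $BA=I$.

For part 3, let $u$ be a column and $v$ a row over $R$. Lemma 5.2 gives

$$\Delta\big(I+t(A+uv)\big)=\Delta(I+tA)+t\,v\,\Delta(I+tA)(I+tA)^{-1}u .$$

The coefficients of $t^n$ give $\det(A+uv)=\det(A)+v\operatorname{adj}(A)u$. The matrix obtained by replacing row $i$ of $A$ with $v$ is $A^{i\leftarrow v}=A+e_i(v-e_i^TA)$. By part 1,

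$$\det(A^{i\leftarrow v})=v\operatorname{adj}(A)\,e_i .$$

This is linear in $v$, and it vanishes when $v=e_j^TA$ with $j\ne i$. Columns are treated symmetrically, and $\det(I)=1$ is a case of (2).

For part 4, linearity gives $\det(A)=\sum_ja_{ij}\det(A^{i\leftarrow e_j^T})$. In $A^{i\leftarrow e_j^T}$, move row $i$ to the top and column $j$ to the left by $i+j-2$ adjacent swaps. Each swap changes the sign, by part 3. The intermediate matrices are given by a term, so open induction shows that the total factor is $(-1)^{i+j}$.

The resulting matrix $A'$ has first row $e_1^T$ and lower right block $A[i|j]$. Hence $\Delta(I+tA')=(1+t)\,\Delta(I+tA[i|j])$. Comparing the coefficients of $t^n$ gives $\det(A')=\det(A[i|j])$. ∎

The other hard matrix identities of [SC04] are equivalent to the inversion principle over $\mathrm{LA}$, so they too are theorems of $\mathrm{LAP}$.

Ken and Kuroda [KK23] verify Mulmuley's rank algorithm in a theory $\mathrm{LAPPD}$. This is $\mathrm{LAP}$ together with identity (1) for matrices over the rational function field $\mathbb F(X)$. They also show that, in any model of $\mathrm{LAP}$, these matrices again form a model of $\mathrm{LAP}$. Applying Theorem 7.1 in that model removes their extra axiom.

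**Corollary 8.3.** *The theories $\mathrm{LAPPD}$ and $\mathrm{LAP}$ coincide. In particular, the properties of matrix rank that [KK23] proves in $\mathrm{LAPPD}$ are provable in $\mathrm{LAP}$.*

## 9 Recovering V#L from the Identities

We now let the determinant be an uninterpreted function symbol $\mathrm{Det}$ from square integer matrices to integers. To avoid presupposing iterated products, we read (2) as follows: if a sequence satisfies $q_0=1$ and $q_i=q_{i-1}c_{ii}$ for $1\le i\le n$, then $\mathrm{Det}(C)=q_n$.

**Theorem 9.1.** *Let $T\supseteq\mathbf{VTC}^0$ be a theory that proves:*

* *a polynomial bound on the length of $\mathrm{Det}$;*
* *$\Sigma^B_0$-comprehension for formulas containing $\mathrm{Det}$ and the function symbols of $\mathbf{VTC}^0$;*
* *the identities (1) and (2) for $\mathrm{Det}$.*

*Then $T$ contains $V\#L$ and proves $\mathrm{Det}(A)=\det(A)$ for all square $A$.*

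By Theorem 7.1, $V\#L$ itself satisfies these hypotheses with $\mathrm{Det}=\det$. So it is the least theory that does.

*Proof.* We argue in $T$, where comprehension gives induction for the same formulas. By (1) and (2), $\mathrm{Det}$ is unchanged by multiplication with a unitriangular matrix. It is also unchanged by conjugation with a permutation matrix $P$, since $\mathrm{Det}(P)\mathrm{Det}(P^T)=\mathrm{Det}(I)=1$.

**Step 1: Solving unitriangular systems.** Let $U$ be an upper unitriangular $m\times m$ matrix and $u$ a column. Guided by Cramer's rule, use comprehension to form the column $x$ with entries

$$x_j=-\mathrm{Det}(M_j),\qquad M_j=\begin{pmatrix}U&u\\ e_j^T&0\end{pmatrix}.$$

We prove $Ux=u$ by downward induction on the row. Suppose $(Ux)_i=u_i$ for all $i>j$. Put

$$y=u_j-\sum_{i>j}U_{ji}x_i,\qquad z=(0,\dots,0,y,x_{j+1},\dots,x_m)^T .$$

Then $u-Uz$ vanishes in coordinates $j,\dots,m$, and

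$$M_j\begin{pmatrix}I&-z\\0&1\end{pmatrix}=\begin{pmatrix}U&u-Uz\\ e_j^T&-y\end{pmatrix}.$$

List the rows and columns of the right side in the order $1,\dots,j-1,m+1,j,\dots,m$. The matrix becomes upper triangular, with one diagonal entry $-y$ and all others $1$. Hence $\mathrm{Det}(M_j)=-y$. So $x_j=y$, which says that $(Ux)_j=u_j$.

**Step 2: Powering.** The equations $Y_0=I$ and $Y_{i+1}-Y_iA=0$ for $i<k$ form a linear system in the entries of $Y_0,\dots,Y_k$. It is upper unitriangular when the unknowns are listed by decreasing $i$. By Step 1 it has a solution, and induction on $i$ gives the usual polynomial bound on the lengths of the entries. This is the axiom of $V\#L$.

**Step 3: Uniqueness.** We may now use $\det$ and the results of Sections 6 to 8. No further induction will mention $\mathrm{Det}$. By (2), the two functions agree on triangular matrices. We extend this in three stages.

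*(a) Matrices $X$ with $\det(X\langle k\rangle)\ne0$ for all $1\le k\le n$.* Let $L$ be the upper triangular matrix whose row $n-k+1$ consists of $n-k$ zeros followed by the first row of $\operatorname{adj}(X\langle k\rangle)$. By Corollary 8.2, $LX$ is lower triangular, with diagonal entries $\det(X\langle k\rangle)$. Therefore

$$\det(L)\,\mathrm{Det}(X)=\mathrm{Det}(LX)=\det(LX)=\det(L)\det(X).$$

This number is nonzero, so we may cancel $\det(L)$.

*(b) Matrices $A$ with $d=\det(A)\neq0$.* For an integer $\mu$ put $Y=I+\mu\operatorname{adj}(A)$, so that $AY=A+\mu dI$. By Corollary 8.1, $\det(Y\langle k\rangle)$ is a polynomial in $\mu$ with constant term $1$, and $\det((AY)\langle k\rangle)$ is a polynomial in $\mu$ with leading coefficient $d^k$.

Choose $\mu$ larger than the absolute values of all coefficients of these $2n$ polynomials. A nonzero integer root divides the lowest nonzero coefficient, so $\mu$ is a root of none of them. Thus (a) applies to $Y$ and $AY$, and

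$$\mathrm{Det}(A)\det(Y)=\mathrm{Det}(AY)=\det(A)\det(Y).$$

Cancel $\det(Y)\neq0$.

*(c) Matrices $A$ with $\det(A)=0$.* Since $G_0(A)=I$ and $G_n(A)=0$, there is $j<n$ with $G_j(A)\ne0$ and $G_{j+1}(A)=0$. By (7), $AG_j(A)=d_{j+1}(A)I$. Taking $\det$ gives $d_{j+1}(A)^n=0$, so $AG_j(A)=0$.

Let $x$ be a nonzero column of $G_j(A)$, with last nonzero entry $x_i$. Let $C$ be $I$ with column $i$ replaced by $x$, and let $D$ be $I$ with column $i$ replaced by zero. Both are triangular, with $\mathrm{Det}(C)=x_i$ and $\mathrm{Det}(D)=0$. Column $i$ of $AC$ is zero, so $AC=ACD$. Hence $\mathrm{Det}(A)\,x_i=0$, and $\mathrm{Det}(A)=0$. ∎

## 10 Removing Matrix Powering

The inversion principle can be stated in $\mathrm{LA}$, although our proof of it uses powering. We show that $\mathrm{LA}$ does not suffice, which settles another problem from [SC04].

**Theorem 10.1.** *There is a model of $\mathrm{LA}$ with scalar field $GF(2)$ that contains square matrices $A,B$ with $AB=I$ and $BA\ne I$.*

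The key observation is that over $GF(2)$ each term of $\mathrm{LA}$ has constant degree in the entries of its arguments. We combine this with a forcing construction in the style of Paris and Wilkie [PW85]. The link between inversion and the pigeonhole principle is from Soltys and Urquhart [SU04]. See [Kra97] for a related use of degree lower bounds, and [GGRT26] for lower bounds on rank principles.

A *polynomial calculus* derivation over $GF(2)$ from a set $E$ starts with members of $E$ and the Boolean axioms $x^2-x$. It proceeds by adding two lines or multiplying a line by a variable. Let $\delta(E)$ be the least degree of a *refutation*, that is, a derivation of $1$. Let $\mathrm{PHP}_n$ consist of the polynomials

$$1-\sum_{j\le n}x_{ij},\qquad x_{ij}x_{i'j}\ \ (i\ne i'),\qquad x_{ij}x_{ij'}\ \ (j\ne j'),$$

where $1\le i,i'\le n+1$ and $1\le j,j'\le n$. Razborov [Raz98] proved that $\delta(\mathrm{PHP}_n)>n/2$.

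Say that $E$ *decides* a set $F$ of polynomials if either $F\subseteq E$, or $1+f\in E$ for some $f\in F$.

**Lemma 10.2.** *Let $E$ be a finite refutable set, and let $F$ be a finite set of polynomials of degree at most $d$. Then some finite $E'\supseteq E$ decides $F$ and satisfies $\delta(E')\ge\delta(E)-2d$.*

*Proof.* Among the sets $E\cup F$ and $E\cup\{1+f\}$ for $f\in F$, choose $E'$ with the largest value $D$ of $\delta$.

For each $f\in F$, multiply a degree-$D$ refutation of $E\cup\{1+f\}$ by $f$. The polynomial $f(1+f)$ follows from the Boolean axioms in degree $2d$. So we obtain a derivation of $f$ from $E$ of degree at most $D+2d$. Following these derivations with the refutation of $E\cup F$ gives $\delta(E)\le D+2d$. ∎

*Proof of Theorem 10.1.* Fix a countable nonstandard model $\mathcal N$ of true arithmetic and a nonstandard $n\in\mathcal N$. Razborov's theorem and Lemma 10.2 hold in $\mathcal N$.

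The indices of our model are the elements of $\mathcal N$ bounded by $n^c$ for some standard $c$. Call a family of polynomials in the $x_{ij}$ *tame* if it is coded in $\mathcal N$ and its degrees have a standard bound. A *condition* is a coded set $E\supseteq\mathrm{PHP}_n$ with $\delta(E)\ge n/2-c\log n$ for some standard $c$. No condition has a refutation of standard degree.

**Step 1: A chain of conditions.** We build conditions $\mathrm{PHP}_n=E_0\subseteq E_1\subseteq\cdots$ that meet two kinds of requirements.

1. Each tame set is decided by some $E_k$.
2. Let $(F_{i,1},\dots,F_{i,\ell})_{i\le m}$ be a tame family of sets, where $\ell$ is standard and $m$ is an index. Let $\beta$ be a Boolean function of $\ell$ arguments. Once the sets at position $i$ are decided, its *value* is $\beta$ applied to the $\ell$ outcomes. We require that some $E_k$ decides positions $0$ and $m$. If their values are true and false respectively, it must also decide positions $i$ and $i+1$ with values true and false, for some $i<m$.

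Any condition can be extended to meet a requirement of the first kind, by Lemma 10.2. For the second kind, perform a binary search inside $\mathcal N$, using Lemma 10.2 to decide each position visited. The lemma is used $O(\log n)$ times with a fixed standard $d$, so the result is again a condition. There are only countably many requirements, so one chain meets them all.

**Step 2: Evaluating polynomials.** For a polynomial $f$ of standard degree, exactly one of $f$ and $1+f$ lies in $\bigcup_kE_k$. Put $\nu(f)=0$ in the first case and $\nu(f)=1$ in the second.

If $f$ is derivable from some $E_k$ in standard degree, then $\nu(f)=0$, since otherwise some condition would have a refutation of standard degree. It follows that $\nu$ is a ring homomorphism onto $GF(2)$.

If $\nu$ vanishes on a tame family, then the first requirement puts the whole family inside one $E_k$. Hence $\nu$ also vanishes on the sum of the family, computed in $\mathcal N$.

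**Step 3: The model.** The matrices of the model are the entrywise images $\nu(X)$ of tame matrices $X$ whose dimensions are indices. Put $\Sigma(\nu(X))=\nu(\Sigma X)$, which is well defined by Step 2. Interpret the scalar inverse as the identity map.

Given a term with parameters, choose tame representatives of the parameters and evaluate the term formally in $\mathcal N$. Induction on terms shows the following.

* Index values depend only on indices and dimensions, and are polynomially bounded in them.
* Degrees have a standard bound that does not depend on the index variables. Indeed, only the binary scalar product raises degrees.
* The value of the term in the model is the image under $\nu$ of its formal value.

In particular, the matrices are closed under $\lambda$-terms. The recursions for $\Sigma$ hold formally, and so they hold in the model. The other axioms, apart from induction, are immediate.

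For induction, consider an open formula $\psi(i)$ with parameters. Each of its atomic formulas says that $\nu$ vanishes on a certain set. For an equation between scalars, or between matrices of equal dimensions, this is the set of formal differences. In the remaining cases it is $\emptyset$ or $\{1\}$. For $i\le m$ these sets form a tame family. If $\psi(0)$ holds and $\psi(m)$ fails, the second requirement supplies an $i$ with $\psi(i)\wedge\neg\psi(i+1)$. So open induction holds.

**Step 4: The counterexample.** Let $X$ be the $(n+1)\times(n+1)$ matrix formed by $(x_{ij})$ and a final zero column. Put $A=\nu(X)$ and $B=A^T$. Each entry of $XX^T-I$ is derivable from $\mathrm{PHP}_n$ in degree $2$, so $AB=I$. The last diagonal entry of $BA$ is $0$, so $BA\ne I$. ∎

## 11 Conclusions and Open Problems

Matrix powering and open induction prove the determinant identities and the Cayley–Hamilton theorem over every commutative ring. Over the integers the identities characterize $V\#L$, in the sense of Theorem 9.1. The inclusion $V\#L\subseteq\mathbf{VNC}^2$ is strict unless $\mathsf{DET}=\mathbf{NC}^2$. We do not separate the two theories unconditionally.

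Theorem 9.1 does not apply to statements that make no mention of the determinant. It remains open whether $\mathbf{VNC}^1$ proves the inversion principle, and whether this principle has polynomial-size Frege proofs. The method of Section 10 depends on terms having constant degree and does not extend to those systems. It would also be interesting to know whether a principle of this kind axiomatizes the $\forall\Sigma^B_0$ consequences of $V{\oplus}L$ over $\mathbf V^0(2)$.
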